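\documentclass[oneside,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalheight=22.5 true cm, totalwidth=16 true cm]{geometry}
\usepackage{hyperref}

\title[Zilber's dichotomy for partial difference fields]{Zilber's dichotomy for partial difference fields and almost-simple difference algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{ex}[theo]{Example}

\newcommand{\s}{\sigma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\G}{\mathcal{G}}
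\newcommand{\cb}{\operatorname{cb}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\trd}{\operatorname{trd}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}


\begin{abstract}
We prove Zilber's dichotomy for fields with $n$ commuting automorphisms, in every characteristic and without a finite-dimensionality assumption: an extension of difference type $t$ is modular unless it involves the fixed field of a subgroup of $\Z^n$ of rank $n-t$, possibly twisted by Frobenius. It follows that an almost-simple partial difference algebraic group is either commutative, with all pure subvarieties of its powers being cosets, or has a power with a non-constant rational function taking values in such a fixed field.
\end{abstract}

\maketitle

\section*{Introduction}

The generic solution of a system of algebraic difference equations on the lattice $\Gamma=\Z^n$ generates a field extension $M/k$ on which $\Gamma$ acts by automorphisms $\s^\gamma$. The size of $M/k$ is measured by its \emph{type} $t\leq n$: the values of the solution on a box of side $N$ have transcendence degree of order $N^t$. For $n=2$, the equations
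$$\s_1(x)=x\qquad\text{and}\qquad x\,\s_1(x)\,\s_2(x)=1$$
both have type $1$. The solutions of the first form a field, and so they carry the incidence geometry of points and lines in a plane. The purpose of this article is to show that fixed fields are the only source of such geometry.

A $\Gamma$-subfield $A$ of a $\Gamma$-field $L$ is \emph{$t$-closed} if it contains every element of $L$ of type less than $t$ over $A$. We call $M/k$ \emph{modular} if, in any $\Gamma$-field generated by finitely many copies of $M$ over an extension of $k$, any two $t$-closed intermediate fields are algebraically independent over their intersection. This is the field-theoretic form of local modularity (cf.\ \cite[Chapter 7]{Pil}). Let $p$ be the characteristic exponent and $\Lambda$ a subgroup of $\Gamma$. An element $y$ is \emph{$\Lambda$-periodic} if for every $\lambda\in\Lambda$ it satisfies an equation $\s^{a\lambda}(y)=y^{p^b}$ with $a\geq 1$ and $b\in\Z$. We say that $M/k$ \emph{involves a fixed field} if some compositum $EM$ of $M$ with a $\Gamma$-field $E\supseteq k$ contains an element of type $t$ over $E$ that is periodic for a subgroup of rank $n-t$. Our main result is the following (Theorem~\ref{theo: main}).

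\begin{theoremA}
A finitely generated extension of $\Gamma$-fields of type $t\geq 0$, in any characteristic, is modular if and only if it does not involve a fixed field.
\end{theoremA}

A regular extension $M/k$ is \emph{almost-simple} if every additional relation, over any extension of $k$, lowers its type. For these extensions we obtain Zilber's dichotomy in its usual form (Theorem~\ref{theo: dichotomy}).

\begin{theoremB}
Let $M/k$ be almost-simple of type $t$. Then exactly one of the following holds.
\begin{enumerate}
\item $M/k$ is modular.
\item For some subgroup $\Lambda$ of rank $n-t$, the fraction field of some tensor power of $M/k$ contains a $\Lambda$-periodic element outside $k$.
\end{enumerate}
\end{theoremB}

Our starting point was Wibmer's Jordan-H\"older theorem \cite{Wib}, which for $n=1$ decomposes affine difference algebraic groups into almost-simple ones, and his description of the almost-simple groups of type $1$. McGrath \cite{McG} extended the decomposition to all $n$ and all types and proposed the study of the resulting almost-simple factors. For these we prove the following (Theorem~\ref{theo: groups}). Here $k$ is algebraically closed and the group need not be affine. A subvariety is \emph{$t$-pure} if it has no non-constant rational function of type less than $t$.

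\begin{theoremC}
Let $G$ be an almost-simple $\Gamma$-algebraic group of type $t$. Then exactly one of the following holds.
\begin{enumerate}
\item The function field of $G$ is modular. In this case $G$ is commutative and every $t$-pure $\Gamma$-subvariety of a power of $G$ is a coset.
\item For some subgroup $\Lambda$ of rank $n-t$, some power of $G$ has a non-constant $\Lambda$-periodic rational function.
\end{enumerate}
\end{theoremC}

The alternative can often be decided. We attach to $M/k$ a cone $\Delta\subseteq\Hom(\Gamma,\R)$, and case (2) forces the top-dimensional part of $\Delta$ into one linear space of dimension $t$. For instance, every lattice equation $x_{i,j+1}=f(x_{i,j},x_{i+1,j})$, with $f$ a rational function depending on both variables, is modular (Example~\ref{ex: three points}). For subgroups of tori we get an explicit criterion (Corollary~\ref{cor: tori}). Modularity also yields a Jordan-H\"older theorem for field extensions that carry no group structure (Corollary~\ref{cor: JH}).

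For $n=1$ and $t=0$ the dichotomy is due to Chatzidakis and Hrushovski \cite{CH} in characteristic zero and to Chatzidakis, Hrushovski and Peterzil \cite{CHP} in general. It is the basis of Hrushovski's proof of the Manin-Mumford conjecture \cite{Hru}. We use this case as an input, in the stronger form proved by Pillay and Ziegler \cite{PZ} and by Chatzidakis \cite{Cha}. For $n\geq 2$ there are two new difficulties. First, by a theorem of Hrushovski, $\Gamma$-fields have no model companion; see \cite{HK}, where a non-elementary framework is developed. Second, there are the intermediate types $0<t<n$, to which finite-dimensional methods do not apply. We know of no earlier dichotomy for these types. In the parallel setting of several commuting derivations, Moosa, Pillay and Scanlon \cite{MPS} showed that a regular type that is not locally modular is non-orthogonal to the generic type of a subgroup of the additive group. In Theorem B the conclusion is a field.

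The central step of the proof is Proposition~\ref{prop: commutation}. Given a generic solution $(a,b)$, we vary $a$ while fixing $b$ and the values of $a$ on a half-space. We vary $b$ in the same way, using a second half-space. If both variations are made at once, the equations still hold on each of the two half-spaces. When the half-spaces are in sufficiently general position, a count of transcendence degrees shows that they hold everywhere. This gives modularity, except when a subgroup of rank $n-t$ acts with finite-dimensional orbits. That case is then reduced to one automorphism.

Several ingredients have models elsewhere. The cone $\Delta$ is a version for fields of the invariants of Bieri and Strebel \cite{BS}, Bieri and Groves \cite{BG} and Brookes and Groves \cite{BrG}. It is also close to the variety of a tropical ideal \cite{MR}. The tail fields of Section~\ref{sec: cone} imitate the Rokhlin-Sinai description of the Pinsker algebra. Playing different half-spaces against each other is familiar from the rigidity theory of higher rank actions (see, e.g., \cite{EW}). Section~\ref{sec: groups} adapts Zilber's indecomposability argument and the argument of Hrushovski and Pillay \cite{HP} on one-based groups.

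The article is organized as follows. Section~\ref{sec: notation} fixes notation. Section~\ref{sec: cone} introduces $\Delta$ and relates it to the type. Section~\ref{sec: commuting} proves that the two variations commute, and Section~\ref{sec: reduction} deduces the reduction to finite-dimensional orbits. Theorems A and B are proved in Section~\ref{sec: dichotomy}, and Theorem C in Section~\ref{sec: groups}.

\section{Notation and preliminaries}\label{sec: notation}

This section collects our conventions and some standard facts from field theory and difference algebra.

Let $\Gamma=\Z^n$ with $n\geq 1$. A \emph{$\Gamma$-field} is a \emph{perfect} field with an action $\gamma\mapsto\s^\gamma$ of $\Gamma$. A field with $n$ commuting endomorphisms gives a $\Gamma$-field on passing to its inversive closure and then to the perfect closure. We write $\Fr(y)=y^p$, where $p$ is the characteristic exponent.

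For a tuple $x$ put $x_\gamma=\s^\gamma(x)$, and $x_S=(x_\gamma)_{\gamma\in S}$ for $S\subseteq\Gamma$. If $E$ is a $\Gamma$-field, $E\gen{x}$ is the perfect closure of $E(x_\Gamma)$. We call $L/E$ \emph{finitely generated} if $L$ is algebraic over $E\gen{x}$ for a finite tuple $x$. A \emph{character} is a homomorphism $\chi\colon\Gamma\to\R$, and its \emph{rank} is the rank of $\chi(\Gamma)$. We write $x_{\chi<c}$ for the family of all $x_\gamma$ with $\chi(\gamma)<c$.

A subfield $E$ of a perfect field $L$ is \emph{closed} if it is relatively algebraically closed, and $\cl$ denotes the relative algebraic closure. If $E$ is closed, then $L/E$ is regular. So for any extension $E'/E$ the ring $L\otimes_EE'$ is a domain, and its fraction field $L_{E'}$ is regular over $E'$. We write $L^{\otimes m}$ for the fraction field of the $m$-th tensor power of $L/E$. Applied to $\Gamma$-fields, these constructions give $\Gamma$-fields. We never need to extend an action of $\Gamma$ to an algebraic closure, which may be impossible for $n\geq2$.

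We write $M\perp_EN$ if $EM$ and $EN$ are algebraically independent over $E$. Let $M,N\subseteq L$ with $N$ closed. The \emph{canonical base} $\cb(M/N)$ is the closure in $L$ of the fields of definition of the loci over $N$ of the finite tuples from $M$. It is a $\Gamma$-field if $M$, $N$ and $L$ are. We use the following standard facts.
\begin{itemize}
\item $\cb(M/N)$ is the smallest closed subfield $C$ of $N$ with $M\perp_CN$.
\item Every element of $\cb(M/N)$ is algebraic over the compositum of finitely many copies of $M$ that are independent over $N$.
\item For closed $A$ and $B$, the conditions $A\perp_{A\cap B}B$, $\cb(A/B)\subseteq A$ and $\cb(B/A)\subseteq B$ are equivalent.
\end{itemize}

Let $\Gamma'$ be a subgroup of $\Gamma$. An element $y$ is \emph{$\Gamma'$-free} over $E$ if $y_{\Gamma'}$ is algebraically independent over $E$, and \emph{$\Gamma'$-algebraic} otherwise. The relation of $\Gamma'$-algebraic dependence is a pregeometry. Its dimension, the $\Gamma'$-transcendence degree $\trd_{\Gamma'}$, is additive in towers \cite[Section 4.1]{Lev}.

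The \emph{type} of $y$ over $E$ is the largest rank of a subgroup for which $y$ is free, and $-1$ if $y$ is algebraic. The type of $L/E$ is the largest type of an element of $L$. (Remark~\ref{rem: growth} compares this with the description in the introduction.) For $t\geq0$ we say that $E$ is \emph{$t$-closed} in $L$, or that $L/E$ is \emph{$t$-pure}, if every element of $L\smallsetminus E$ has type at least $t$ over $E$. Finally, for a subgroup $\Lambda$, an element $y$ is \emph{$\Lambda$-finite} over $E$ if $\trd(y_\Lambda/E)<\infty$. An extension is $\Lambda$-finite if all its elements are.

\section{The cone of a difference field extension}\label{sec: cone}

In this section we record which half-spaces determine a solution up to algebraic ambiguity, and we show that this information determines the type.

\subsection{Locality of algebraic dependence}

Let $x=(x^1,\ldots,x^m)$ be a tuple in a $\Gamma$-field extension of $E$. A \emph{position} is a pair $\nu=(\gamma,i)$, and $x_\nu=\s^\gamma(x^i)$. Translations, distances and characters refer to the first component. Fix a translation invariant total order $\prec$ on the positions. For any character $\chi$ we can choose $\prec$ to \emph{refine} $\chi$, meaning that $\chi(\mu)<\chi(\nu)$ implies $\mu\prec\nu$.

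Fix also a rational convex polytope $K\subseteq\R^n$ with $0$ in its interior, and let $K_N$ be the set of positions with $\gamma\in NK$. Call $\nu\in K_N$ \emph{$N$-dependent} over $E$ if $x_\nu$ is algebraic over $E(x_\mu\mid \mu\in K_N,\ \mu\prec\nu)$. For an initial segment $S$ of $K_N$, the number of positions in $S$ that are not $N$-dependent is $\trd(x_S/E)$.

\begin{lemma}\label{lemma: locality}
There are a number $r$ and a finite tuple $e$ in $E$ with the following property. For every $N$ and every $N$-dependent position $\nu=(\gamma,i)$, the element $x_\nu$ is algebraic over the field generated by $e_\gamma$ and the $x_\mu$ with $\mu\in K_N$, $\mu\prec\nu$ and $|\mu-\nu|\leq r$.
\end{lemma}
\begin{proof}
By Gordan's lemma the monoid $\Sigma=\{(N,\gamma)\mid\gamma\in NK\cap\Gamma\}$ is finitely generated. If $(N',\gamma)\in\Sigma$, then $K_N+\gamma\subseteq K_{N+N'}$ by convexity. So $\Sigma$ acts on the pairs $(N,\nu)$ with $\nu\in K_N$. Applying $\s^\gamma$ shows that the set of pairs with $\nu$ being $N$-dependent is stable under this action. By Dickson's lemma it is generated by finitely many pairs. Choose an algebraic relation witnessing the dependence for each generator. Translates of these relations serve for all other pairs.
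\end{proof}

\begin{cor}\label{cor: fg}
If $L/k$ is finitely generated, so is $A/k$ for every intermediate $\Gamma$-field $A$.
\end{cor}
\begin{proof}
Apply the lemma to generators of $L/k$, with $E=A$. The $N$-dependent positions over $A$ and over $k\gen e$ are the same. So $L\perp_{k\gen e}A$, and $A$ is algebraic over $k\gen e$.
\end{proof}

\subsection{Tail fields}

\begin{defi}
Let $L/E$ be an extension of $\Gamma$-fields. For $y\in L$ let $\Delta(y/E)$ be the set of characters $\chi$ such that $y$ is transcendental over $E(y_{\chi<0})$. Put
$$\Delta(L/E)=\bigcup_{y\in L}\Delta(y/E)\qquad\text{and}\qquad E_\chi=\{y\in L\mid\chi\notin\Delta(y/E)\}.$$
\end{defi}

Note that $E_{s\chi}=E_\chi$ for $s>0$.

\begin{lemma}\label{lemma: tail}
If $L$ is algebraic over $E\gen x$ for a finite tuple $x$, then
$$E_\chi=\bigcap_{c\in\R}\cl\big(E(x_{\chi<c})\big).$$
\end{lemma}
\begin{proof}
Let $y\in E_\chi$. Then $y$ is algebraic over $E(y_D)$ for a finite set $D$ on which $\chi<0$. By iteration, $y$ is algebraic over $E(y_{\chi<c})$ for every $c$. Since $y$ is algebraic over $E(x_F)$ for a finite set $F$, it lies in the right-hand side.

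Conversely, let $y$ lie in the right-hand side. Apply Lemma~\ref{lemma: locality} to $x$ over $E\gen y$, with an order refining $\chi$. The tuple $e$ is algebraic over $E(y_{\chi<\rho})$ for some $\rho>0$. Let $S$ be the initial segment of $K_N$ on which $\chi<-\rho$, and let $E'=E(y_{\chi<0})$. A position in $S$ that is $N$-dependent over $E\gen y$ is already $N$-dependent over $E'$. Hence $x_S\perp_{E'}y$. For large $N$ the element $y$ is algebraic over $E(x_S)$. So it is algebraic over $E'$.
\end{proof}

Thus, for finitely generated $L/E$, the set $E_\chi$ is a closed $\Gamma$-subfield, and $(E_\chi)_\chi=E_\chi$. It follows that $\Delta(L/E)=\bigcup_i\Delta(x^i/E)$, and that for every intermediate $\Gamma$-field $M$
\begin{equation}\label{eq: tower}
\Delta(L/E)=\Delta(L/M)\cup\Delta(M/E).
\end{equation}

\subsection{The cone and the type}

The next proposition is an analog of the dimension theorem of Bieri and Groves. The quadratic function in its proof is borrowed from \cite{BS}. A \emph{circuit} is a minimal algebraically dependent family. Each of its members is algebraic over the others.

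\begin{prop}\label{prop: BG}
An element $y$ is $\Gamma'$-free over $E$ if and only if some $\chi\in\Delta(y/E)$ is injective on $\Gamma'$.
\end{prop}
\begin{proof}
If $\chi$ is injective on $\Gamma'$ and $y_{\Gamma'}$ contains a circuit, translate its $\chi$-largest member to $0$. This shows $\chi\notin\Delta(y/E)$.

For the converse we use the following count. Let a family be indexed by $\Z^s\times I$ with $I$ finite, and let $h$ be a real function on the index set. Suppose that each member is algebraic over $E$ and members at bounded distance with smaller $h$. Then the members in a box of side $N$ are algebraic over those near its boundary. So their transcendence degree is $O(N^{s-1})$. In particular, taking for $h$ an injective character, we see that freeness is preserved when a subgroup is replaced by an overgroup of finite index.

We may therefore enlarge $\Gamma'$ so that $\Gamma=\Gamma'\oplus\Z^l$ and $y$ is free for $\Gamma'$ but for no $\Gamma'\oplus\Z e_j$, where $e_1,\ldots,e_l$ is the basis of $\Z^l$. Fix an injective character $\chi'$ of $\Gamma'$. For $u\in\R^l$ put $\chi_u(\gamma',v)=\chi'(\gamma')+u\cdot v$. Suppose that no $\chi_u$ lies in $\Delta(y/E)$.

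Call a finite set $D\subseteq\Gamma$ a \emph{rule} if $y$ is algebraic over $E(y_D)$. Take a circuit in $\Gamma'\oplus\Z e_j$. Among its members with the largest $e_j$-coordinate, translate the one with the largest $\chi'$ to $0$. The other members form a rule $D_j^+$. The smallest $e_j$-coordinate gives a rule $D_j^-$ in the same way. There are $U,\varepsilon>0$ such that $\chi_u\leq-\varepsilon$ on $D_j^\pm$ whenever $\pm u_j\geq U$. The cube $[-U,U]^l$ is compact. So, after decreasing $\varepsilon$, there is a finite list of rules, including the $D_j^\pm$, such that every $u\in\R^l$ satisfies $\chi_u\leq-\varepsilon$ on one of them.

Let $R\geq1$ bound the length of the $\Z^l$-components in these rules. Put $\delta=\varepsilon/(2R^2)$, $\rho=\max\{R,U/(2\delta)\}$ and
$$h(\gamma',v)=\chi'(\gamma')+\delta|v|^2.$$
To $\gamma=(\gamma',v)$ assign a rule $D$ from the list with $\chi_{2\delta v}\leq-\varepsilon$ on $D$. If $\pm v_j\geq\rho$ for some $j$, choose such a $j$ and take $D=D_j^\pm$. For $d=(d',w)\in D$ we have
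$$h(\gamma+d)-h(\gamma)=\chi_{2\delta v}(d)+\delta|w|^2<0.$$
Moreover, if $\gamma$ lies in the slab where all $|v_j|\leq\rho+R$, then so does $\gamma+D$. Our count therefore applies to this slab, with $\Z^s=\Gamma'$. It contradicts the $\Gamma'$-freeness of $y$.
\end{proof}

For $T\subseteq\{1,\ldots,n\}$ let $\Gamma_T$ denote the corresponding coordinate subgroup.

\begin{cor}\label{cor: type}
Let $L/E$ be an extension of $\Gamma$-fields and $y\in L$.
\begin{enumerate}
\item If $y$ is transcendental, its type is the largest rank of a character in $\Delta(y/E)$. It is at least $t$ if and only if $y$ is $\Gamma_T$-free for some $T$ with $|T|=t$.
\item The element $y$ is $\Lambda$-finite if and only if every $\chi\in\Delta(y/E)$ vanishes on $\Lambda$.
\item If $L/E$ is finitely generated of type at most $t$, then $\trd_{\Gamma_T}(L/E)<\infty$ for $|T|=t$.
\end{enumerate}
\end{cor}
\begin{proof}
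Point (1) is immediate from the proposition. Let $\lambda_1,\ldots,\lambda_l$ be linearly independent modulo a subgroup $\Gamma_0$, and let $y$ be $(\Gamma_0+\Z\lambda_j)$-algebraic for each $j$. A circuit in $\Gamma_0+\Z\lambda_j$ makes each of its two extreme layers $\Gamma_0$-algebraic over its other layers. Hence all translates of $y$ by $\sum_j\Z\lambda_j$ are $\Gamma_0$-algebraic over finitely many of them. With $\Gamma_0=\Gamma_T$ this gives (3). With $\Gamma_0=0$ it shows that $y$ is $\Lambda$-finite if and only if it is $\Z\lambda$-algebraic for all non-zero $\lambda\in\Lambda$. Now (2) follows from the proposition.
\end{proof}

By (1), the elements of $L$ of type less than $t$ over $E$ form a $t$-closed $\Gamma$-subfield, the \emph{$t$-closure} of $E$. Likewise, the $\Lambda$-finite elements form a closed $\Gamma$-subfield, and $\Lambda$-finiteness is transitive.

\begin{rem}\label{rem: growth}
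Order the positions over $\mathbb N^n$ by a translation invariant order refining the total degree. By Dickson's lemma, the positions that are transcendental over their predecessors form a finite union of translated coordinate orthants. Each orthant gives a free coordinate subgroup. Hence, in type $t\geq0$, the transcendence degree on a box of side $N$ has order $N^t$. So $t$ is the degree of the dimension polynomial.
\end{rem}

\subsection{Pure extensions}

Fix $t\geq0$ and put
$$d(M/E)=\sum_{|T|=t}\trd_{\Gamma_T}(ME/E).$$
We write $d(x/E)$ for $d(E\gen x/E)$. The function $d$ is additive in towers and finite for finitely generated extensions of type at most $t$. It vanishes exactly when the type is less than $t$.

Two $\Gamma$-fields are \emph{$t$-independent} over $E$ if they are independent over $E$ for $\Gamma_T$-algebraic dependence, for all $T$ with $|T|=t$. Algebraic independence implies $t$-independence. So does an equality $d(M/N)=d(M/E)<\infty$ with $E\subseteq N$.

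\begin{lemma}\label{lemma: purity}
Let $M$ and $N$ be intermediate $\Gamma$-fields of $U/E$, with $N$ closed in $U$ and $N/E$ being $t$-pure. If $M$ and $N$ are $t$-independent over $E$, then $M\perp_EN$.
\end{lemma}
\begin{proof}
An element $y\in\cb(M/N)$ is algebraic over the copies $M_1,\ldots,M_s$ of $M$ in a tensor power of $U/N$. Each $M_i$ is $t$-independent from $M_1\cdots M_{i-1}$ over $N$, and from $N$ over $E$. By transitivity, $M_1\cdots M_s$ is $t$-independent from $N$ over $E$. As $y\in N$, it follows that $y$ is $\Gamma_T$-algebraic over $E$ whenever $|T|=t$. By purity $y\in E$.
\end{proof}

\begin{cor}\label{cor: pure}
If $L/E$ is $t$-pure and $E'/E$ is regular, then $L_{E'}/E'$ is $t$-pure. Towers and tensor products of $t$-pure extensions are $t$-pure.
\end{cor}
\begin{proof}
Let $y\in L_{E'}$ have type less than $t$ over $E'$. Then $E'\gen y$ is $t$-independent from $L$ over $E$, hence independent by Lemma~\ref{lemma: purity}. So $y$ is algebraic over $E'$, and $y\in E'$. The claim for towers is clear, and the claim for tensor products follows.
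\end{proof}

\section{Commuting variations}\label{sec: commuting}

We now prove the commutation statement described in the introduction. The argument uses only transcendence degrees, so inseparability plays no role.

\begin{prop}\label{prop: commutation}
Let $L/k$ be finitely generated and let $A,B$ be closed intermediate $\Gamma$-fields with $L=\cl(AB)$. If $\chi$ and $\psi$ are characters with $\chi+\psi\notin\Delta(L/k)$, then
$$\cb(A/B_\chi)\subseteq A_\psi.$$
\end{prop}
\begin{proof}
Put $\theta=\chi+\psi$. If $\theta=0$, then $L/k$ is algebraic and there is nothing to prove. By Corollary~\ref{cor: fg} there are finite tuples $a,b$ with $A=\cl(k\gen a)$ and $B=\cl(k\gen b)$. Fix $c\in\R$ and put
$$P=P_c=\cl\big(B(a_{\chi<c})\big),\qquad Q=Q_c=\cl\big(A(b_{\psi<c})\big).$$
Forget the action of $\Gamma$ and form the fraction field of $L'\otimes_PL\otimes_QL''$, where $L'$ and $L''$ are copies of $L$. Let $a'_\gamma\in L'$ and $b'_\gamma\in L''$ be the copies of $a_\gamma$ and $b_\gamma$. Write $\equiv$ if two families satisfy the same polynomial relations over $k$. By construction
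\begin{equation}\label{eq: variations}
\begin{gathered}
(a'_\Gamma,b_\Gamma)\equiv(a_\Gamma,b_\Gamma)\equiv(a_\Gamma,b'_\Gamma),\\
a'_\gamma=a_\gamma\ \text{ if }\chi(\gamma)<c,\qquad b'_\gamma=b_\gamma\ \text{ if }\psi(\gamma)<c.
\end{gathered}
\end{equation}
Put $x=(a,b)$ and $x'_\gamma=(a'_\gamma,b'_\gamma)$. We first show that $x'_\Gamma\equiv x_\Gamma$.

\emph{Step 1: a simplex adapted to $\theta$.} Since $\theta\notin\Delta(L/k)$, there is a finite set $D$, on which $\theta<0$, such that each coordinate of $x$ is algebraic over $k$ and its own translates by $D$. Choose a basis $\eta_1,\ldots,\eta_n$ of $\Hom(\Gamma,\Q)$ such that $\theta$ is a combination of the $\eta_j$ with positive coefficients. Choose it so close to $\theta$ that every $\eta_j$ is negative on $D$. For a positive integer $J$ consider the simplex
$$K=\Big\{v\in\R^n\ \Big|\ \eta_j(v)\leq1\text{ for all }j,\ \ \textstyle\sum_j\eta_j(v)\geq-J\Big\}.$$
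Take $J$ so large that $\theta<0$ on the facet $\sum\eta_j=-J$. By compactness there is an $\varepsilon>0$ with $\sum\eta_j\geq-J+\varepsilon$ on $K\cap\{\theta\geq-\varepsilon\}$. For large $N$ it follows that
\begin{equation}\label{eq: tent}
\gamma+D\subseteq NK\quad\text{ for all }\gamma\in NK\text{ with }\theta(\gamma)\geq-\varepsilon N.
\end{equation}

\emph{Step 2: counting.} Apply Lemma~\ref{lemma: locality} to $x$ over $k$, with this $K$ and an order refining $\theta$. Let $N$ be large and let $\nu=(\gamma,i)$ be $N$-dependent. We claim that $x'_\nu$ is algebraic over $k(x'_\mu\mid\mu\in K_N,\ \mu\prec\nu)$.

Suppose $\theta(\gamma)\geq-\varepsilon N$. Since $a'_\Gamma\equiv a_\Gamma$ and $b'_\Gamma\equiv b_\Gamma$, the element $x'_\nu$ is algebraic over $k(x'_{\nu+d}\mid d\in D)$. The claim follows from (\ref{eq: tent}).

Suppose $\theta(\gamma)<-\varepsilon N$. Then $\chi(\gamma)$ or $\psi(\gamma)$ is less than $-\varepsilon N/2$. As $N$ is large, the ball of radius $r$ about $\gamma$ lies in $\{\chi<c\}$ or in $\{\psi<c\}$. On this ball $x'$ agrees with $(a,b')$ or with $(a',b)$. By (\ref{eq: variations}) it satisfies the same relations there as $x$. The claim follows from Lemma~\ref{lemma: locality}.

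Consequently $\trd(x'_{K_N}/k)\leq\trd(x_{K_N}/k)$. On the other hand, for finite $F$ the locus of $b'_F$ over $L'L$ is the base change of the locus of $b_F$ over $Q$, and so it contains $b_F$. Thus every relation of $(a',b')$ over $k$ holds for $(a',b)$, hence for $(a,b)$. We obtain a surjection $k[x'_{K_N}]\to k[x_{K_N}]$ of finitely generated domains that does not lower the dimension. It is therefore an isomorphism. As the sets $NK$ exhaust $\R^n$, we conclude that $x'_\Gamma\equiv x_\Gamma$.

\emph{Step 3: canonical bases.} Let $F\subseteq\Gamma$ be finite and let $Z\subseteq P$ be the field of definition of the locus of $a_F$ over $P$. The base change of this locus is the locus of $a'_F$ over $LL''$. Put $P'=k(b'_\Gamma,a'_{\chi<c})$. This is a subfield of $L''$, because $a'_{\chi<c}=a_{\chi<c}$ lies in $Q$. By Step 2,
$$\trd(a'_F/P')=\trd(a_F/P)=\trd(a'_F/LL'').$$
So $Z$ is algebraic over $P'$, and hence over $L''$. Since $Z\subseteq L$ and $L\perp_QL''$, we get $Z\subseteq Q=Q_c$.

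Now let $c\to-\infty$. The integer $\trd(a_F/P_c)$ is monotone and bounded, so it is eventually constant. From then on $Z$ does not depend on $c$. By Lemma~\ref{lemma: tail}, $Z$ lies in $\bigcap P_c=B_\chi$ and in $\bigcap Q_c=A_\psi$. The first inclusion shows that $Z$ is the field of definition of the locus of $a_F$ over $B_\chi$. As $F$ was arbitrary, the second proves the proposition.
\end{proof}

\section{Reduction to finite-dimensional orbits}\label{sec: reduction}

Throughout this section $L/k$ is finitely generated of type at most $t$, where $t\geq0$. We show that a failure of modularity can be moved into an extension that is $\Lambda$-finite for a subgroup $\Lambda$ of rank $n-t$.

\begin{lemma}\label{lemma: one side}
Let $A,B$ be $t$-closed intermediate $\Gamma$-fields with $L=\cl(AB)$ that are not independent over $A\cap B$. Then there are a character $\chi\in\Delta(L/B)$ of rank $t$ and a closed intermediate $\Gamma$-field $B'$ such that, with $L'=\cl(AB')$,
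\begin{enumerate}
\item $\cb(A/B')=B'\not\subseteq A$,
\item $B'$ is $t$-closed in $L'$,
\item $L'/A$ is $\ker(\chi)$-finite,
\item if $L/B$ is $\Lambda$-finite for a subgroup $\Lambda$, then so is $L'/B'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $y\in\cb(B/A)\smallsetminus B$. It has type $t$ over $B$. By Corollary~\ref{cor: type} there is a $\chi\in\Delta(y/B)$ of rank $t$. Then $y\notin B_\chi$, so $\cb(B_\chi/A)\not\subseteq B_\chi$. Hence $B'=\cb(A/B_\chi)$ is not contained in $A$. We have $L'\perp_{B'}B_\chi$, which gives (1) and (4).

Let $z\in L'$ have type less than $t$ over $B'$. Then $\chi\notin\Delta(z/B_\chi)$, so $z\in(B_\chi)_\chi=B_\chi$. By independence $z\in B'$. This proves (2).

Let $\psi$ be a character that does not vanish on $\ker(\chi)$. For all but countably many $s>0$, the kernel of $\chi+s\psi$ is $\ker(\chi)\cap\ker(\psi)$. Then $\chi+s\psi$ has rank greater than $t$, so it does not lie in $\Delta(L/k)$. Proposition~\ref{prop: commutation} gives $B'\subseteq A_{s\psi}=A_\psi$. Thus every character in $\Delta(L'/A)$ vanishes on $\ker(\chi)$, and (3) follows from Corollary~\ref{cor: type}.
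\end{proof}

\begin{lemma}\label{lemma: chain}
Let $A,B$ be $t$-closed intermediate $\Gamma$-fields. If $L/A$ and $L/B$ are $\Lambda$-finite, then so is $L/(A\cap B)$.
\end{lemma}
\begin{proof}
We construct copies $f_j\colon L\to L_j$ of $L$ over $A\cap B$, starting with $L_0=L$. The map $f_{j+1}$ agrees with $f_j$ on $B$ if $j$ is even, and on $A$ if $j$ is odd. The field $L_{j+1}$ is adjoined to $L_0\cdots L_j$ by a tensor product over this common subfield. All these extensions are regular, so $L$ stays closed. With $A_1=f_2(A)$ we have
$$L_1\cdots L_j\perp_BL_0\qquad\text{and}\qquad L_2\cdots L_j\perp_{A_1}L_0L_1.$$
Moreover, the sequence $(f_2,f_3,\ldots)$ is isomorphic to $(f_0,f_1,\ldots)$. For $j\geq1$ it follows that
$$d(L/k)\geq d(L_{2j}/A)\geq d(L_{2j}/L)\geq d(L_{2j}/L_0L_1)=d(L_{2j}/A_1)=d(L_{2j-2}/A).$$
So $d(L_{2j}/A)=d(L_{2j}/L)$ for some $j\geq1$. By Lemma~\ref{lemma: purity}, $L_{2j}\perp_AL$. Since also $L_{2j}\perp_BL$, the field $\cb(L_{2j}/L)$ lies in $A\cap B$. By transitivity $L_{2j}$ is $\Lambda$-finite over $L$, and by independence it is $\Lambda$-finite over $A\cap B$. Finally, $L_{2j}$ is isomorphic to $L$ over $A\cap B$.
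\end{proof}

\begin{theo}\label{theo: reduction}
Suppose that two $t$-closed intermediate $\Gamma$-fields of $L/k$ are not independent over their intersection. Then there are a subgroup $\Lambda$ of rank $n-t$ and closed intermediate $\Gamma$-fields $A',B'$ such that $A'=\cb(B'/A')\not\subseteq B'$ and such that $L''=\cl(A'B')$ is $t$-pure over $B'$ and $\Lambda$-finite over $A'\cap B'$.
\end{theo}
\begin{proof}
Call the two fields $A$ and $B$. We may assume that $L=\cl(AB)$. Lemma~\ref{lemma: one side} gives $\chi$, $B'$ and $L'$. Put $\Lambda=\ker(\chi)$, so that $L'/A$ is $\Lambda$-finite.

By (1) and (2) the lemma applies again in $L'$, with $(B',A)$ in place of $(A,B)$. It gives a character $\psi\in\Delta(L'/A)$ of rank $t$ and a field $A'=\cb(B'/A')\not\subseteq B'$. As $\psi$ vanishes on $\Lambda$, the extension $L''/B'$ is $\Lambda$-finite by (3). The extension $L''/A'$ is $\Lambda$-finite by (4). Both $A'$ and $B'$ are $t$-closed in $L''$. Now apply Lemma~\ref{lemma: chain}.
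\end{proof}

\section{The dichotomy}\label{sec: dichotomy}

In this section we produce periodic elements from Theorem~\ref{theo: reduction}, treating one generator of $\Lambda$ at a time. We then prove Theorems A and B.

\subsection{Periodic elements}

Let $\lambda_1,\ldots,\lambda_l$ be a basis of $\Lambda$. A \emph{twist} of $\Lambda$ is a group $\T$ generated by operators $\tau_j=\s^{a_j\lambda_j}\Fr^{-b_j}$ for $j=1,\ldots,l$, where $a_j\geq1$ and $b_j\in\Z$. It acts on every $\Gamma$-field, and the fixed elements form a $\Gamma$-subfield. An element is $\Lambda$-periodic if and only if it is fixed by some twist. Such an element is $\Lambda$-finite, so its type is at most $n-l$.

\begin{lemma}\label{lemma: fixed}
Let all fields below carry compatible actions of a group $\T$.
\begin{enumerate}
\item Let $E\subseteq E_1$ and let $y$ be a finite tuple of fixed elements in an extension of $E_1$. Then there is a finite tuple $c$ of fixed elements of $E_1$ with $y\perp_{E(c)}E_1$.
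\item Let $N/B$ be regular, $P$ a subfield of $N$ and $E$ an extension of $B$. Suppose that $EP\subseteq N_E$ contains a fixed element that is transcendental over $E$. Then, for some $s$, the compositum of the $s$ copies of $P$ in $N^{\otimes s}$ contains a fixed element outside $B$.
\item Let $\T$ be a twist of a subgroup of rank $n-t$, and let $E,M_1,\ldots,M_s$ be $\Gamma$-subfields of a $\Gamma$-field. Suppose that $EM_1\cdots M_s$ contains a fixed element of type $t$ over $E$. Then for some $i$, with $E'=EM_1\cdots M_{i-1}$, the field $E'M_i$ contains a fixed element of type $t$ over $E'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The ideal of $y$ over $E_1$ is stable under the action of $\T$ on coefficients. So its reduced Gr\"obner basis has fixed coefficients. Take these as $c$.

(2) The given element $y$ lies in $P(u)$ for a finite tuple $u$ from $E$. Let $s$ exceed the length of $u$. The copies $y_1,\ldots,y_s$ of $y$ in $(N^{\otimes s})_E$ are algebraically independent over $E$. They are algebraically dependent over the compositum of the copies of $P$. By (1), applied over the prime field, they are dependent over finitely many fixed elements of this compositum. These cannot all lie in $B$.

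(3) The given element $y$ is $\Gamma_T$-free over $E$ for some $T$ with $|T|=t$. Choose $i$ such that $y$ is $\Gamma_T$-free over $E'$ but not over $E'M_i$. By (1), applied to finitely many translates of $y$, it is $\Gamma_T$-algebraic over $E'\gen c$ for a fixed tuple $c$ in $E'M_i$. So some entry of $c$ is $\Gamma_T$-free over $E'$.
\end{proof}

We now state the result on one automorphism that we need. Let $(\mathcal U,\s)$ be a sufficiently saturated existentially closed difference field. Call $z\in\mathcal U$ \emph{internal} over a difference subfield $B$ if its type over $B$ is almost internal to the fixed fields. This means that there is a difference subfield $E\supseteq B$, independent over $B$ from the orbit of $z$, such that $z$ is algebraic over $E$ and finitely many $\s$-periodic elements.

By the usual properties of independence, the elements internal over $B$ form an algebraically closed difference field, and they remain internal when $B$ is enlarged. Moreover, $E$ can be chosen independent over $B$ from any given small difference field.

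\begin{theo}[{\cite{PZ} in characteristic zero, \cite{Cha} together with \cite{CHP} in general}]\label{theo: CBP}
Let $C\subseteq A$ be algebraically closed difference subfields of $\mathcal U$. Let $b$ be a finite tuple such that the difference field $B$ generated by $b$ over $C$ has finite transcendence degree over $C$. Then the field of definition of the locus of $b$ over $A$ consists of elements that are internal over $B$.
\end{theo}

\begin{prop}\label{prop: periodic}
Let $A,B$ be closed $\Gamma$-subfields of $L=\cl(AB)$ such that $A=\cb(B/A)\not\subseteq B$ and $L/(A\cap B)$ is $\Lambda$-finite. Then some tensor power of $L/B$ contains a $\Lambda$-periodic element outside $B$.
\end{prop}
\begin{proof}
We construct $\tau_1,\ldots,\tau_j$ and a tensor power $N$ of $L/B$ such that the field $P$ of elements of $N$ fixed by $\tau_1,\ldots,\tau_j$ is not contained in $B$. For $j=0$ take $N=P=L$.

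For the inductive step put $\s=\s^{\lambda_{j+1}}$ and embed $(N,\s)$ into $\mathcal U$. Apply Theorem~\ref{theo: CBP} to the algebraic closures of $A\cap B$ and of a copy of $A$ in $N$, and to finite tuples from $B$. Since $A=\cb(B/A)$, every copy of $A$ consists of elements internal over $B$. Hence so does $N$.

Choose $z\in P\smallsetminus B$. There is a perfect inversive difference field $E\supseteq B$ with $E\perp_BN$ such that $z$ is algebraic over $E$ and finitely many $\s$-periodic elements. Adjoin the orbits of these elements to $E$ one at a time. Since $z$ is transcendental over $B$, independence from $P$ over $B$ is lost at some step. Replace $E$ by the field reached just before this step. Then $E\perp_BP$, and there is an element $e$, fixed by some $\tau_{j+1}=\s^a\Fr^{-b}$, such that $(e,\s(e),\ldots,\s^{a-1}(e))$ is not independent from $P$ over $E$.

By Lemma~\ref{lemma: fixed}~(1), $EP$ contains an element that is fixed by $\tau_{j+1}$ and transcendental over $E$. The extension $BP/B$ is regular, so it is linearly disjoint from $E$. By Lemma~\ref{lemma: fixed}~(2), a compositum of copies of $P$ in a tensor power of $N/B$ contains an element outside $B$ that is fixed by $\tau_{j+1}$. This element is also fixed by $\tau_1,\ldots,\tau_j$.
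\end{proof}

\subsection{Modular extensions}

\begin{defi}
Let $M/k$ be finitely generated of type $t\geq0$.
\begin{itemize}
\item It is \emph{modular} if the following holds whenever a $\Gamma$-field $L$ is generated over a $\Gamma$-subfield $E\supseteq k$ by finitely many $k$-isomorphic copies of $M$: any two $t$-closed intermediate $\Gamma$-fields $A,B$ of $L/E$ satisfy $A\perp_{A\cap B}B$.
\item It \emph{involves a fixed field} if there are a $\Gamma$-field compositum $EM$ with $E\supseteq k$, a subgroup $\Lambda$ of rank $n-t$ and a $\Lambda$-periodic element of $EM$ of type $t$ over $E$.
\item It is \emph{almost-simple} if it is regular and, for every $\Gamma$-field compositum $EM$ with $E\supseteq k$, either $M\perp_kE$ or $EM/E$ has type less than $t$.
\end{itemize}
\end{defi}

The copies and composita in this definition are not required to be independent.

\begin{theo}\label{theo: main}
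A finitely generated extension $M/k$ of type $t\geq0$ is modular if and only if it does not involve a fixed field.
\end{theo}
\begin{proof}
Suppose that modularity fails in $L/E$. This extension is finitely generated of type at most $t$. Let $\Lambda$, $B'$ and $L''$ be given by Theorem~\ref{theo: reduction}. By Proposition~\ref{prop: periodic}, a tensor power of $L''/B'$ contains a $\Lambda$-periodic element $y\notin B'$. By Corollary~\ref{cor: pure}, $y$ has type $t$ over $B'$. It lies in a tensor power of $L/B'$, which is generated over $B'$ by copies of $M$. By Lemma~\ref{lemma: fixed}~(3), $M/k$ involves a fixed field.

Conversely, let $y\in U=EM$ have type $t$ over $E$ and be fixed by a twist $\T$ of a subgroup of rank $n-t$. We may assume that $E$ is closed in $U$.

The numbers $d(z/E)$ are bounded as $z$ ranges over the $\T$-fixed elements of all tensor powers of $U/E$. Indeed, put $\Lambda'=\sum\Z a_j\lambda_j$. If $\Gamma_T\cap\Lambda'\neq0$, then $z$ is $\Gamma_T$-algebraic. Otherwise $\trd_{\Gamma_T}(E\gen z/E)$ is at most the index of $\Gamma_T+\Lambda'$ in $\Gamma$, which is finite. Replacing $U$ by a tensor power, we may therefore assume that $d_0=d(y/E)>0$ is the maximum.

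Let $y_1,y_2,y_3$ be the copies of $y$ in $L=U^{\otimes3}$ and put $z=y_2y_1+y_3$. Let $A$ and $B$ be the $t$-closures of $E\gen{y_1,z}$ and $E\gen{y_2,y_3}$. Since $y_1\notin B$, the locus of $(y_1,z)$ over $B$ is the line with coefficients $y_2,y_3$. So $y_2,y_3\in\cb(A/B)$. They cannot both lie in $A$, because $d(A/E)\leq2d_0$ while $d(y_1,y_2,y_3/E)=3d_0$. Thus $M/k$ is not modular.
\end{proof}

An almost-simple extension $M/k$ remains almost-simple after base change. It is also $t$-pure. Indeed, if $y\in M\smallsetminus k$, then $M/k\gen y$ has type less than $t$, so $y$ has type $t$ by (\ref{eq: tower}).

\begin{theo}\label{theo: dichotomy}
Let $M/k$ be almost-simple of type $t$. Then exactly one of the following holds.
\begin{enumerate}
\item $M/k$ is modular.
\item For some $\Lambda$ of rank $n-t$ and some $m$, the field $M^{\otimes m}$ contains a $\Lambda$-periodic element outside $k$.
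\end{enumerate}
In case (2), every character of rank $t$ in $\Delta(M/k)$ vanishes on $\Lambda$.
\end{theo}
\begin{proof}
If $M/k$ is not modular, there is a $\Lambda$-periodic $y\in EM$ of type $t$ over $E$. Almost-simplicity forces $M\perp_kE$. So (2) holds by Lemma~\ref{lemma: fixed}~(2), with $P=N=M$.

Assume (2). The periodic element has type $t$ by Corollary~\ref{cor: pure}. Lemma~\ref{lemma: fixed}~(3) gives a compositum $EM$ and a $\Lambda$-periodic $y\in EM$ of type $t$ over $E$. So $M/k$ is not modular. Again $M\perp_kE$, and by (\ref{eq: tower})
$$\Delta(M/k)=\Delta(EM/E)=\Delta(EM/E\gen y)\cup\Delta(y/E).$$
As $M$ is not independent from $E\gen y$, the first set on the right has no character of rank $t$. The characters in the second set vanish on $\Lambda$.
\end{proof}

In characteristic zero the element in (2) can be taken to be fixed by $\Lambda$, by passing to a symmetric function of its finite $\Lambda$-orbit.

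\begin{cor}\label{cor: JH}
If $M/k$ has type $t$ and does not involve a fixed field, then its $t$-closed intermediate $\Gamma$-fields form a modular lattice of finite length. In particular, any two maximal chains have the same length, and their steps can be matched by projectivities of the lattice.
\end{cor}
\begin{proof}
The join $A\vee B$ is the $t$-closure of $AB$. The function $d(-/k)$ is bounded and strictly increasing on the lattice. By Theorem~\ref{theo: main} it satisfies $d(A\vee B/k)+d(A\cap B/k)=d(A/k)+d(B/k)$. A lattice with such a function is modular, and the Jordan-H\"older theorem for modular lattices applies.
\end{proof}

\begin{ex}\label{ex: three points}
Let $n=2$ and let $M=k\gen x$ be regular of type $1$. Assume that $x,\s_1(x),\s_2(x)$ is a circuit. This holds for the generic solution of $\s_2(x)=f(x,\s_1(x))$ if $\Gamma$ acts trivially on $k$ and the rational function $f$ depends on both variables. We claim that $M/k$ is modular.

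Let $e_1,e_2$ be the standard basis. The values of $x$ on the upper half-plane are algebraic over the row $x_{\Z e_1}$. So if this row stays free over a $\Gamma$-field $E$, then $M\perp_kE$. If it does not, then $x$ has type at most $0$ over $E$. Hence $x$ is $\Z e_1$-free and $M/k$ is almost-simple. By the symmetry of the triangle, $x$ is also free for $\Z e_2$ and $\Z(e_1-e_2)$.

A character in $\Delta(M/k)$ attains its maximum on $\{0,e_1,e_2\}$ at least twice, so it vanishes on one of $e_1$, $e_2$, $e_1-e_2$. By Proposition~\ref{prop: BG}, none of these three vectors is annihilated by all of $\Delta(M/k)$. So $\Delta(M/k)$ contains characters of rank one with different kernels. This excludes case (2) of Theorem~\ref{theo: dichotomy}.
\end{ex}

\section{Almost-simple difference algebraic groups}\label{sec: groups}

The function field of an almost-simple group need not be almost-simple, since a non-commutative group can have proper subgroups of the same type. We get around this by generating the group from almost-simple subvarieties. In this section $k$ is algebraically closed.

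Let $\G$ be an algebraic group over $k$, not necessarily affine, and let ${}^\gamma\G$ be its base change via $\s^\gamma$. A \emph{$\Gamma$-subvariety} $X$ of $\G$ over a $\Gamma$-field $E\supseteq k$ is a family of geometrically integral closed subvarieties $X_F\subseteq\prod_{\gamma\in F}{}^\gamma\G_E$, indexed by the finite sets $F\subseteq\Gamma$. It is required to be compatible with translations and to have dominant projections. Equivalently, $X$ is the locus over $E$ of a point $x$ of $\G$ such that $E(X)=E\gen x$ is regular over $E$. We call $X$ \emph{$t$-pure} if $E(X)/E$ is $t$-pure, and a subgroup or a coset if all $X_F$ are.

A \emph{$\Gamma$-algebraic group} $G$ is a $\Gamma$-subvariety over $k$ that is a subgroup. It is \emph{almost-simple} if it has type $t\geq0$ and every proper normal $\Gamma$-algebraic subgroup has smaller type. Passing to inversive closures, one sees that this includes the $\s$-integral almost-simple groups of \cite{Wib} and \cite{McG}.

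If $s$ is any point of $G$ and $g$ is generic over $E\gen s$, then $gs$ is generic as well. So $s$ has type at most $t$ over $E$, and $d(s/E)=d(gs/E\gen g)\leq d(k(G)/k)$.

\begin{lemma}\label{lemma: generation}
Let $G$ be almost-simple of type $t$. There are a $\Gamma$-field $E\supseteq k$ and independent almost-simple extensions $M_1,\ldots,M_j$ of $E$ of type $t$ such that $G(M_1\cdots M_j)$ contains a point that is generic over $E$. The extensions $M_i/E$ are isomorphic up to automorphisms of $E$. Moreover, $k(G)/k$ is $t$-pure.
\end{lemma}
\begin{proof}
Start with a generic point $y$ of $G$ over $E_0=k$. If $E_0\gen y/E_0$ is not almost-simple, replace $E_0$ by an extension on which $y$ depends and over which it still has type $t$. We may take this extension to be closed in the field it generates with $y$. Each replacement enlarges the $\Sigma$-stable set of dependent pairs in the proof of Lemma~\ref{lemma: locality}. By Dickson's lemma the process stops. So we may assume that $E_0\gen y/E_0$ is almost-simple of type $t$.

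Let $y_0$ be a copy of $y$ over $E_0$ and $h$ a generic point of $G$, with $y,y_0,h$ independent over $E_0$. Put $E_1=E_0\gen{y_0,h}$ and $y_1=hyy_0^{-1}h^{-1}$. Then $E_1\gen{y_1}/E_1$ is almost-simple, and the locus of $y_1$ over $E_1$ contains $1$. The locus $Z$ of $y_1$ over $k$ contains $1$ and is stable under conjugation. The subgroups generated by the $Z_F$ therefore form a normal $\Gamma$-algebraic subgroup. It contains $y_1$, so it has type $t$ and equals $G$.

Take independent copies $(E_i,y_i)_{i\geq1}$ of $(E_1,y_1)$ over $k$. Let $E$ be the compositum of all $E_i$. Put $M_i=E\gen{y_i}$ and $s_j=y_1\cdots y_j$, and let $W_j$ be the locus of $s_j$ over $E$. Then $W_j\subseteq W_{j+1}$ and
$$d(k(G)/k)\geq d(s_{j+1}/E)\geq d(s_{j+1}/M_{j+1})=d(s_j/E).$$
For some $j$ the second inequality is an equality. Lemma~\ref{lemma: purity} then shows that $s_{j+1}$ is independent from $M_{j+1}$ over $E$. So $W_{j+1}=W_jy_{j+1}$. Comparing dimensions for each $F$, we find $W_j=W_jy_{j+1}$. But $W_j$ is defined over $E_1\cdots E_j$, and $y_{j+1}$ is a generic point of $Z$ over this field. Hence $W_j$ is stable under $Z$, and $W_j=G$.

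Finally, $M_1\cdots M_j/E$ is $t$-pure by Corollary~\ref{cor: pure}. Since $k\gen{s_j}\perp_kE$, the extension $k\gen{s_j}/k$ is $t$-pure.
\end{proof}

\begin{theo}\label{theo: groups}
Let $G$ be an almost-simple $\Gamma$-algebraic group of type $t$. Then exactly one of the following holds.
\begin{enumerate}
\item $k(G)/k$ is modular.
\item For some $\Lambda$ of rank $n-t$ and some $m$, the field $k(G^m)$ contains a $\Lambda$-periodic element outside $k$.
\end{enumerate}
In case (1), $G$ is commutative and every $t$-pure $\Gamma$-subvariety of a power of $G$, over any $\Gamma$-field extension of $k$, is a coset. Case (1) holds if $\Delta(k(G)/k)$ contains two characters of rank $t$ with different kernels.
\end{theo}
\begin{proof}
If (2) holds, the periodic element has type $t$ by purity. Lemma~\ref{lemma: fixed}~(3) and Theorem~\ref{theo: main} then exclude (1).

Suppose that (1) fails. There are a $\Gamma$-field $U=E'\gen g$, with $g$ generic in $G$ over $k$, and a $\Lambda$-periodic $y\in U$ of type $t$ over $E'$. Let $E$ and $N=M_1\cdots M_j$ be as in Lemma~\ref{lemma: generation}, with generic point $s\in G(N)$. Work in the fraction field of $U\otimes_kN$. The point $w=sg^{-1}$ is generic over $UE$. So $y$ has type $t$ over $E''=E'E\gen w$, and $y\in E''N$. By Lemma~\ref{lemma: fixed}~(3), some $M_i/E$ involves a fixed field.

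By symmetry, all $M_i/E$ are in case (2) of Theorem~\ref{theo: dichotomy}, for the same twist $\T$. Since $\Delta(k(G)/k)\subseteq\bigcup_i\Delta(M_i/E)$, this already proves the last assertion of the theorem.

For each $i$ take a smallest tensor power of $M_i/E$ with a $\T$-fixed element $z_i\notin E$, and identify its last factor with $M_i$. Let $E^\sharp$ be the tensor product over $E$ of all the other factors, independent from $N$. Then $z_i\in E^\sharp M_i$ is transcendental over $E^\sharp$. By almost-simplicity, each $M_i$ has type less than $t$ over $E^\sharp\gen{z_1,\ldots,z_j}$. Hence so does $s$. As $s$ is generic over $E^\sharp$, finitely many translates of the $z_i$ depend on $E^\sharp\gen s$ over $E^\sharp$. By Lemma~\ref{lemma: fixed}~(1), $E^\sharp\gen s$ contains a $\T$-fixed element that is transcendental over $E^\sharp$. Lemma~\ref{lemma: fixed}~(2) now gives (2).

From now on assume (1). Let $X\subseteq G^m$ be $t$-pure over a $\Gamma$-field $E$. Let $x$ be generic in $X$ and let $g$ be generic in $G^m$ over $E\gen x$. The field $L=E\gen{g,gx}$ is generated over $E$ by $2m$ copies of $k(G)$. Its subfields $A=E\gen{gx}$ and $B=E\gen g$ are each independent from $x$ over $E$. So they are $t$-closed by Corollary~\ref{cor: pure}.

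The locus of $gx$ over $B$ is $gX$, and by modularity it is defined over $A$. Let $x'$ be generic in $X$ over $L$. The $A$-isomorphism $A\gen x\to A\gen{x'}$ maps $g$ to $gxx'^{-1}$. Hence $gxx'^{-1}X=gX$. So $X_FX_F^{-1}$ stabilizes $X_F$ for every $F$, which means that $X$ is a coset.

To prove commutativity, let $h,x\in G$ and $g\in G^2$ be independent generic points over $k$. Put $w=g\cdot(x,hxh^{-1})$. In $L=k\gen{h,x,g}$ the field $B=k\gen{h,g}$ is $t$-closed. Let $A$ be the $t$-closure of $k\gen w$. The locus of $w$ over $B$ is $gC$, where $C$ is the graph of conjugation by $h$. By modularity $gC$ is defined over $A$, and so is $C=(gC)^{-1}gC$. The group $C$ is also defined over $k\gen h$. Since $w$ is independent from $h$ and $k\gen h/k$ is $t$-pure, $A\cap k\gen h=k$. Thus conjugation by a generic point of $G_F$ is defined over $k$, and $G_F$ is commutative.
\end{proof}

We conclude with subgroups of tori, where the alternative is explicit. Let $\mathfrak p$ be a prime ideal of the group ring $\Z[\Gamma]$ with $\mathfrak p\cap\Z=0$, and put $R=\Z[\Gamma]/\mathfrak p$. Let $t$ be the transcendence degree of $R$ over $\Z$. The equations $\prod_\gamma\s^\gamma(x)^{f_\gamma}=1$, for $\sum f_\gamma\s^\gamma\in\mathfrak p$, define a $\Gamma$-algebraic subgroup $G_{\mathfrak p}$ of $\mathbb G_m$ with character group $R$. For $n=1$ and $t=0$ in characteristic zero, the next corollary is the toric case of the criterion used in \cite{Hru}.

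\begin{cor}\label{cor: tori}
The group $G_{\mathfrak p}$ is almost-simple of type $t$. Its function field fails to be modular if and only if there is a subgroup $\Lambda$ of rank $n-t$ such that the image of $\s^\lambda$ in $R\otimes\Q$ lies in $p^\Z$ for every $\lambda\in\Lambda$. If there is no such subgroup, then every $\Gamma$-subvariety $X\subseteq G_{\mathfrak p}^m$ over $k$ is stable under a $\Gamma$-algebraic subgroup $H$ such that $X/H$ has type less than $t$.
\end{cor}
\begin{proof}
The $\Gamma$-algebraic subgroups correspond to the ideals $I$ of $R$ with $R/I$ torsion-free. The coordinate $x$ is $\Gamma'$-free on such a subgroup exactly when $\Z[\Gamma']$ embeds into $R/I$. So the type is $t$ for $I=0$ and smaller otherwise.

If $\Lambda$ is as in the statement, then $x$ is $\Lambda$-periodic. Conversely, let $f$ be a non-constant element of $k(G_{\mathfrak p}^m)$ that is fixed by a twist $\T$ of a subgroup of rank $n-t$. This field is the fraction field of the group algebra of $R[1/p]^m$. The generator $\tau_j$ acts on $R[1/p]^m$ as multiplication by $\mu_j=p^{-b_j}\s^{a_j\lambda_j}$.

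Write $f=P/Q$ with $P,Q$ coprime in the group algebra of a finitely generated subgroup. By flatness they remain coprime for every larger such subgroup. Hence $\tau_j(P)=uP$ and $\tau_j(Q)=uQ$ for a unit $u$, that is, a scalar multiple of a character. So the finite set of differences of elements of $\operatorname{supp}(P)\cup\operatorname{supp}(Q)$ is stable under $\mu_j$. It contains a non-zero element because $f$ is not constant. As $R$ is a domain, each $\mu_j$ is a root of unity. Suitable multiples of the $\lambda_j$ therefore generate a subgroup as in the statement. The criterion now follows from Theorem~\ref{theo: groups}.

For the last claim let $x$ be generic in $X$ and let $B$ be the $t$-closure of $k$ in $k\gen x$. By Theorem~\ref{theo: groups}, the locus of $x$ over $B$ is a coset $Hx$. Each $H_F$ is a subtorus of a split torus, so $H$ is defined over $k$. From $Hx\subseteq X$ we get $HX=X$. The characters that are trivial on $H$ take values in $B$ at $x$. So $X/H$ has type less than $t$.
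\end{proof}

\begin{ex}
The group $G$ defined by $x\,\s_1(x)\,\s_2(x)=1$ has type $1$ and is modular in every characteristic by Example~\ref{ex: three points}. So every $\Gamma$-subvariety of $G^m$ over $k$ is the preimage of a finite-dimensional one under a quotient homomorphism. The graph of a $\Gamma$-equivariant rational map $G^m\dashrightarrow G^l$ is $1$-pure, hence a coset. Thus every such map is a translate of a homomorphism (of the perfections, in positive characteristic).
\end{ex}

\begin{thebibliography}{CHP02}

\bibitem[BG84]{BG} R.~Bieri and J.~R.~J. Groves, \emph{The geometry of the set of characters induced by valuations}, J. Reine Angew. Math. 347 (1984), 168--195.

\bibitem[BS80]{BS} R.~Bieri and R.~Strebel, \emph{Valuations and finitely presented metabelian groups}, Proc. London Math. Soc. (3) 41 (1980), 439--464.

\bibitem[BrG00]{BrG} C.~J.~B. Brookes and J.~R.~J. Groves, \emph{Modules over crossed products of a division ring by an abelian group I}, J. Algebra 229 (2000), 25--54.

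\bibitem[Cha12]{Cha} Z.~Chatzidakis, \emph{A note on canonical bases and one-based types in supersimple theories}, Confluentes Math. 4 (2012), no.~3, 1250004.

\bibitem[CH99]{CH} Z.~Chatzidakis and E.~Hrushovski, \emph{Model theory of difference fields}, Trans. Amer. Math. Soc. 351 (1999), 2997--3071.

\bibitem[CHP02]{CHP} Z.~Chatzidakis, E.~Hrushovski and Y.~Peterzil, \emph{Model theory of difference fields, II: Periodic ideals and the trichotomy in all characteristics}, Proc. London Math. Soc. (3) 85 (2002), 257--311.

\bibitem[EW05]{EW} M.~Einsiedler and T.~Ward, \emph{Entropy geometry and disjointness for zero-dimensional algebraic actions}, J. Reine Angew. Math. 584 (2005), 195--214.

\bibitem[Hru01]{Hru} E.~Hrushovski, \emph{The Manin-Mumford conjecture and the model theory of difference fields}, Ann. Pure Appl. Logic 112 (2001), 43--115.

\bibitem[HP87]{HP} E.~Hrushovski and A.~Pillay, \emph{Weakly normal groups}, Logic Colloquium '85, North-Holland, 1987, 233--244.

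\bibitem[HK19]{HK} T.~Hyttinen and K.~Kangas, \emph{An AEC framework for fields with commuting automorphisms}, arXiv:1904.10828.

\bibitem[Lev08]{Lev} A.~Levin, \emph{Difference algebra}, Springer, 2008.

\bibitem[MR18]{MR} D.~Maclagan and F.~Rinc\'on, \emph{Tropical ideals}, Compos. Math. 154 (2018), 640--670.

\bibitem[McG26]{McG} O.~McGrath, \emph{A Jordan-H\"older theorem for affine partial difference algebraic groups}, arXiv:2612.29070.

\bibitem[MPS08]{MPS} R.~Moosa, A.~Pillay and T.~Scanlon, \emph{Differential arcs and regular types in differential fields}, J. Reine Angew. Math. 620 (2008), 35--54.

\bibitem[Pil96]{Pil} A.~Pillay, \emph{Geometric stability theory}, Oxford University Press, 1996.

\bibitem[PZ03]{PZ} A.~Pillay and M.~Ziegler, \emph{Jet spaces of varieties over differential and difference fields}, Selecta Math. (N.S.) 9 (2003), 579--599.

\bibitem[Wib20]{Wib} M.~Wibmer, \emph{Almost-simple affine difference algebraic groups}, arXiv preprint, 2020.

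\end{thebibliography}

\end{document}
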